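\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem*{Main}{Theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\sa}{\mathsf{a}}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
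\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Cell}{Cell}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{A decomposition theorem for generalized Calogero-Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent We construct a semisimple perverse sheaf on the generalized Calogero-Moser space of any complex reflection group, at any parameter, which plays the role of the direct image from a symplectic resolution. Its stalks count the simple modules of the rational Cherednik algebra, and its cohomology is the graded space of class functions on the group. We deduce a formula, in terms of cellular characters, for the intersection cohomology of every Calogero-Moser space and of the minimal models of $(\h \oplus \h^*)/W$.
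\end{abstract}
\maketitle

\section{Introduction}

In this paper we relate the topology of the singular Calogero-Moser spaces $X = X_{\cc}(W)$ to the representations of the rational Cherednik algebras $H = H_{0,\cc}(W)$. When $X$ is smooth, Etingof and Ginzburg, \cite{EG}, showed that there is one simple $H$-module over each point, and that $\dim H^{2j}(X)$ is the number of conjugacy classes of elements $g \in W$ with $\codim \h^g = j$. Smoothness is rare. Unless the irreducible factors of $W$ are symmetric groups, groups $G(m,1,n)$ or $G_4$, the space $X$ is singular for every $\cc$ and $(\h \oplus \h^*)/W$ has no projective symplectic resolution, \cite{B2}, \cite{GK}.

We show that the algebra $H$ is a substitute for the missing resolution. Over a symplectic leaf $S$ of $X$ the simple $H$-modules span a local system. Let $\cE_S$ be its quotient by the radical of the Euler form taken transversally to $S$ (see Definition \ref{defn:E}). We call
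\begin{equation}\label{eq:M}
\cM = \bigoplus_S \IC(\overline{S}, \cE_S)
\end{equation}
the \textit{McKay sheaf}. The open leaf contributes $\IC(X)$. Let $R_j(W)$ be the space of class functions supported on $\{ g \mid \codim \h^g = j\}$, and let $\Cell_{\cc}(W)$ be the span of the Calogero-Moser cellular characters of Bonnaf\'e and Rouquier, \cite{BR}.

\begin{Main}
Let $W$ be any complex reflection group and $\cc$ any parameter.
\begin{enumerate}
\item The stalk of $\cM$ at any $z \in X$ lies in even degrees. Its total dimension is the number of simple $H$-modules with central character $z$.
\item The groups $\IH^m(\overline{S},\cE_S)$ vanish for odd $m$, and
\[
\bigoplus_S \IH^{2j - \codim S}(\overline{S},\cE_S) \simeq R_j(W).
\]
\item The space $\Cell_{\cc}(W)$ is the direct sum of its intersections with the $R_j(W)$, and
\[
\IH^{2j}(X) \simeq \Cell_{\cc}(W) \cap R_j(W).
\]
\end{enumerate}
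\end{Main}

\noindent The right-hand side of (3) can be computed inside $\C W$, by Lemma \ref{lem:gaudin}. For generic $\cc$ it is also the intersection cohomology of any $\mathbb{Q}$-factorial terminalization of $(\h \oplus \h^*)/W$ (Corollary \ref{cor:terminal}). This is a McKay correspondence that does not require a resolution to exist.

The closest earlier results concern smooth varieties: the theorem of Etingof and Ginzburg, its equivariant version by Bonnaf\'e and Shan, \cite{BS}, and the theorem of Ginzburg and Kaledin on symplectic resolutions, \cite{GK}. For singular $X$, Bonnaf\'e and Rouquier, \cite[Conjecture COH]{BR}, proposed a description of the ordinary cohomology ring in terms of families. We make no claim about ring structures, and we recover the Betti numbers that they predict only when $X$ is rationally smooth (Corollary \ref{cor:family}).

Part (1) comes from a decomposition theorem for an arbitrary algebra of finite global dimension that is finite over its centre (Theorem \ref{thm:general}). Its proof uses the convolution formalism of Chriss and Ginzburg, \cite{CG}, and detects multiplicities by intersection forms, as de Cataldo and Migliorini do in \cite{dCM}. That such an algebra constrains the geometry of its centre was seen, on the level of Grothendieck groups, in \cite{DITV}. For parts (2) and (3) we push $\cM$ forward to $\h/W$. Bellamy's factorization of the fibres, \cite{B1}, reduces the calculation to the fibre over zero, where we adapt an argument of Mirkovi\'c and Vilonen, \cite{MV}. The resulting Lemma \ref{lem:fibre} is an analogue of the characteristic cycle isomorphism for symplectic resolutions in \cite{BLPW}.

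\section{The rational Cherednik algebra}\label{sec:cherednik}

\subsection{Definitions and notation}

Let $W \subset GL(\h)$ be a finite group generated by reflections and put $n = \dim \h$. We allow $\h^W \neq 0$. For a reflection $s$, choose $\alpha_s \in \h^*$ and $\alpha_s^\vee \in \h$ spanning the images of $s-1$, with $(\alpha_s^\vee,\alpha_s) = 2$, and let $\lambda_s$ be the non-trivial eigenvalue of $s$ on $\h$. Given a conjugation invariant function $\cc$ on the reflections, $H = H_{0,\cc}(W)$ is the quotient of $T(\h \oplus \h^*) \rtimes W$ by the relations
\[
[x,x'] = [y,y'] = 0, \qquad [x,y] = - \sum_s \cc(s) (y,\alpha_s)(\alpha_s^\vee,x) s \qquad (x,x' \in \h^*,\ y,y' \in \h).
\]
We write $Z$ for its centre, $X = \Spec Z$, and $\ee \in \C W$ for the trivial idempotent.

The following facts are proved in \cite{EG} and \cite{G}. The algebra $H$ is filtered with associated graded $\C[\h \oplus \h^*] \rtimes W$, so it has finite global dimension. It is a finite module over the normal domain $Z$. Over the smooth locus $X_{\mathrm{reg}}$ it is Azumaya, and its simple modules there restrict to the regular representation of $W$. The ring $Z$ is free of finite rank over $\C[\h]^W \otimes \C[\h^*]^W$. This gives morphisms
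\[
\pi : X \rightarrow \h/W, \qquad \varpi : X \rightarrow \h^*/W,
\]
and we put $\Lambda = \pi^{-1}(0)$ and $\Lambda' = \varpi^{-1}(0)$.

Giving $\h$ and $\h^*$ opposite weights defines an action of $\C^\times$ on $H$. As $(\pi,\varpi)$ is finite, the fixed points in $X$ form the finite set $\Lambda \cap \Lambda'$. For a suitable choice of sign, $\Lambda = \bigsqcup_z \Lambda_z$ and $\Lambda' = \bigsqcup_z \Lambda'_z$ are the unions of the attracting and of the repelling sets of the fixed points $z$. The simple modules over the fixed points are indexed by $\Irr W$. The characters belonging to one fixed point form a \textit{Calogero-Moser family}.

Constructible sheaves have complex coefficients and all functors between them are derived. The complexes $\IC$ are perverse, and $\IH^m(X',\cE) = H^{m - \dim X'}(X',\IC(X',\cE))$.

\subsubsection{Symplectic leaves}

The Poisson variety $X$ has finitely many symplectic leaves. They are locally closed subvarieties, and $X_{\mathrm{reg}}$ is the open one. The isomorphism class of the algebra $H/\mathfrak{m}_z H$ is constant as $z$ moves in a leaf. For all this see \cite[Theorems 4.2 and 7.8]{BG}.

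\begin{lem}\label{lem:half}
For every leaf $S$, both $\Lambda \cap S$ and $\Lambda' \cap S$ have dimension at most $\frac{1}{2} \dim S$.
\end{lem}

\begin{proof}
The elements of $\C[\h^*]^W$ Poisson commute, so their differentials span an isotropic subspace of each cotangent space of $S$. Thus $\dim \varpi(S) \le \frac12 \dim S$. The restriction of $\varpi$ to $\Lambda$ is finite, which gives the bound for $\Lambda \cap S$. The other bound is symmetric.
\end{proof}

\subsubsection{Cellular characters}

Let $R(W) = \bigoplus_j R_j(W)$ be the space of class functions, with the bilinear form for which $\Irr W$ is orthonormal. The $R_j(W)$ are mutually orthogonal. For $b \in \h$ with stabilizer $W_b$, and a representation $\chi$ of $W_b$, put
\[
\Delta(b,\chi) = H \otimes_{\C[\h] \rtimes W_b} \chi,
\]
where $\C[\h]$ acts on $\chi$ by evaluation at $b$. This module is supported on $\pi^{-1}(b)$; here and below $b$ also denotes its image in $\h/W$. In Grothendieck groups we extend the notation linearly to $\chi \in R(W_b)$.

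The scheme $\Lambda$ is finite and flat over $\h^*/W$. Hence each irreducible component $C$ has dimension $n$, and it meets $X_{\mathrm{reg}}$ by Lemma \ref{lem:half}. Let $m_C(\chi)$ be the length of $\Delta(0,\chi)$ over the localization of $H$ at the generic point of $C$. Equivalently, it is the multiplicity of the coherent sheaf $\ee \Delta(0,\chi)$ along $C$. The \textit{cellular character} of $C$, \cite{BR}, is $\sum_{\chi \in \Irr W} m_C(\chi) \chi$. We write $\Cell_{\cc}(W)$ for the span of these characters. Its orthogonal complement is
\[
\cN(W) = \{ \chi \in R(W) \mid m_C(\chi) = 0 \text{ for all } C \}.
\]
The next lemma is a form of the description of cellular characters by Gaudin operators in \cite{BR}. For $x \in \h^*$, and $v$ in the complement $\h^*_{\mathrm{reg}}$ of the reflecting hyperplanes, put
\[
G_x(v) = \sum_s \frac{2\cc(s)}{1 - \lambda_s} \frac{(\alpha_s^\vee,x)}{(\alpha_s^\vee,v)} \, s \ \in \C W.
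\]

\begin{lem}\label{lem:gaudin}
A class function $\chi$ lies in $\cN(W)$ if and only if $\chi(G_x(v)^m) = 0$ for all $x$, $v$ and $m \ge 0$.
\end{lem}

\begin{proof}
Over $\h^*_{\mathrm{reg}}$ the Dunkl embedding, \cite[\S 4]{EG}, identifies $H$ with $\C[\h \times \h^*_{\mathrm{reg}}] \rtimes W$. The linear functions on the first factor are the elements $x - G_x$. For a representation $\chi$, the module $\Delta(0,\chi) = \C[\h^*] \otimes \chi$ becomes the trivial bundle on $\h^*_{\mathrm{reg}}$ with fibre $\chi$, and these functions act on the fibre at $v$ by the commuting operators $-G_x(v)$. Every component of $\Lambda$ dominates $\h^*/W$. So the numbers $m_C(\chi)$ are the multiplicities of the joint eigenvalues of these operators, for general $v$. A linear combination of such multiplicities vanishes exactly when the same combination of the traces of all powers vanishes.
\end{proof}

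\subsection{Factorizing the rational Cherednik algebra}

We need the factorization of \cite{B1} on an \'etale neighbourhood, and not only on a fibre. Fix $b \in \h$. Put $P = W_b$, a reflection group by Steinberg's theorem, and write $H(P)$, $X(P)$, $\Delta_P$ for the objects attached to $P$, acting on $\h$, with the restricted parameter.

Let $\h^\circ \subset \h$ be the open set where $\alpha_s \neq 0$ for all $s \notin P$. Points of $\h^\circ$ have stabilizer contained in $P$, so $\h^\circ/P \rightarrow \h/W$ is \'etale. Choose an affine open neighbourhood $\Omega$ of $b$ in $\h^\circ/P$ that contains no other point over $b \in \h/W$. A subscript $\Omega$ denotes base change to $\Omega$.

\begin{prop}\label{prop:fact}
As a $\C[\Omega]$-algebra, $H_\Omega$ is a matrix algebra over $H(P)_\Omega$. In particular $X_\Omega \simeq X(P)_\Omega$. The resulting Morita equivalence takes $\Delta(b,\chi)$ to $\Delta_P(b,\chi)$.
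\end{prop}

\begin{proof}
The formulas of Bezrukavnikov and Etingof, \cite[Theorem 3.2]{BE}, give such an isomorphism after completing at $b$, and they remain valid at $t=0$ by \cite{B1}. Their only denominators are the $\alpha_s$ with $s \notin P$. They therefore define a homomorphism from $H_\Omega$ to the algebra of matrices of size $|W/P|$ over $H(P)_\Omega$.

Filter both sides by the degree in $y$, and let $\widetilde{\Omega} \subset \h^\circ$ be the preimage of $\Omega$. The associated graded map is the isomorphism that comes from $\h \times_{\h/W} \Omega = W \times_P \widetilde{\Omega}$. Thus the homomorphism is bijective.

The Morita equivalence is multiplication by the characteristic function $f$ of $\widetilde{\Omega}$, and $f H_\Omega f \simeq H(P)_\Omega$ is the identity on $\C[\widetilde{\Omega}] \rtimes P$. Since $f$ acts as $1$ on $\chi$, the last claim follows.
\end{proof}

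Translation by $b \in \h^P$ is an automorphism of $H(P)$ taking $\Delta_P(b,\chi)$ to $\Delta_P(0,\chi)$. So questions about $X$ near $\pi^{-1}(b)$ become questions about $X(P)$ near its fibre over $0$.

\begin{lem}\label{lem:graded}
The subspaces $\cN(W)$ and $\Cell_{\cc}(W)$ are graded for $R(W) = \bigoplus_j R_j(W)$.
\end{lem}

\begin{proof}
Let $P$ be a parabolic subgroup, and choose $v_0 \in \h^*$ with stabilizer $P$. As $t \to 0$, the element $t\, G_x(v_0 + tv)$ tends to the corresponding element $G_x(v)$ for $P$. By Lemma \ref{lem:gaudin}, restriction maps $\cN(W)$ into $\cN(P)$.

Next we show that induction maps $\cN(P)$ into $\cN(W)$. The space $\cN(P)$ is spanned by differences $\chi_+ - \chi_-$ of representations. The coherent sheaves
\[
\ee H \otimes_{\C[\h] \rtimes P} (\C[\h^P] \otimes \chi_\pm)
\]
on $X \times \h^P$ are flat over $\h^P$. Their fibres over $b$ are the sheaves $\ee\Delta(b,\Ind_P^{W_b} \chi_\pm)$, of dimension $n$. For general $b$ we have $W_b = P$, and the two fibres have the same cycle by Proposition \ref{prop:fact}. By specialization of cycles, \cite[\S 10.1]{F}, so do the fibres over $0$. Hence $\Ind(\chi_+ - \chi_-) \in \cN(W)$.

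It follows that $\cN(W)$ is stable under $\Ind \circ \Res$, which is multiplication by the permutation character of $W/P$. The value of this character at $g$ depends only on the conjugacy class of the pointwise stabilizer $P_g$ of $\h^g$. It is non-zero exactly when $P_g$ is conjugate into $P$. By triangularity, these characters span all functions of the class of $P_g$, and in particular all functions of $\codim \h^g$. So $\cN(W)$ is graded, and so is its orthogonal complement.
\end{proof}

\section{Algebras of finite global dimension}\label{sec:general}

In this section only, $Z$ is any finitely generated commutative $\C$-algebra and $X = \Spec Z$. We let $H$ be any $Z$-algebra of finite global dimension that is a finite $Z$-module. Modules are finitely generated. For a closed point $z \in X$, let $K_z$ be the vector space with basis the simple $H/\mathfrak{m}_z H$-modules.

\subsection{The transverse Euler form}

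Let $X' \subset X$ be closed and irreducible, of dimension $d$. Call a smooth dense open set $U \subset X'$ \textit{good} if $H \otimes_Z \cO_U$ is locally free and the radicals of its fibres have constant dimension. Good open sets exist.

The radicals are the kernels of the trace form, so over a good $U$ they form a subbundle. The quotient by this subbundle is \'etale locally a product of matrix algebras. Thus the spaces $K_z$ form a local system $\mathcal{K}_U$ with finite monodromy. On an \'etale neighbourhood of $z \in U$, each simple module $L$ at $z$ extends to an $H$-module $L_U$ that is locally free over $\cO_U$ and has simple fibres. The same holds for right modules.

For simple modules $L'$ (right) and $L$ (left) at $z$, put
\begin{equation}\label{eq:form}
(L',L)_U = \sum_i (-1)^i \dim \Tor_i^H(L',L_U) = \sum_i (-1)^i \rk_U \Tor_i^H(L'_U,L_U).
\end{equation}
The second equality follows by resolving $L'$ by the Koszul complex of $L'_U$ for local coordinates on $U$. It shows that the pairing is locally constant in $z$.

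\begin{defn}\label{defn:E}
The local system $\cE_{X'}$ is the quotient of $\mathcal{K}_U$ by $\{ \ell \mid (L',\ell)_U = 0 \text{ for all } L'\}$.
\end{defn}

This definition is compatible with \'etale base change and with Morita equivalence. The local system $\cE_{X'}$ is defined over $\mathbb{Q}$ and has finite monodromy, so it is self-dual.

\begin{thm}\label{thm:general}
Only finitely many of the $\cE_{X'}$ are non-zero. The stalk and the costalk of
\[
\bigoplus_{X'} \IC(X',\cE_{X'})[-\dim X']
\]
at any point $z$ lie in even degrees, and each has total dimension $\dim K_z$.
\end{thm}

The proof takes up the rest of the section. It also attaches cohomology classes to $H$-modules, and these are used in Section \ref{sec:mckay}.

\subsection{Decomposing the diagonal}

Let each of $A, B$ be either $H$ or the structure sheaf of a smooth variety, not necessarily connected, that is projective over $X$. Write $G(A,B)$ for the complexified Grothendieck group of coherent $A \otimes_Z B^{\mathrm{op}}$-modules. The derived tensor product over $B$ is bounded. Followed by the derived direct image along $Y$ when $B = \cO_Y$, it defines an associative product
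\[
G(A,B) \times G(B,B') \rightarrow G(A,B').
\]
For varieties this is the convolution of \cite[\S 5.2]{CG}. In the same way these groups act on the Grothendieck groups of modules supported over a given closed subset of $X$.

\begin{lem}\label{lem:diagonal}
There exist a smooth variety $Y$, a projective morphism $\rho : Y \rightarrow X$, and classes $\sa \in G(H,\cO_Y)$ and $\sa' \in G(\cO_Y,H)$ with $\sa \sa' = [H]$.
\end{lem}

\begin{proof}
Since we may take disjoint unions, the products $\sa\sa'$, for varying $Y$, form a subspace of $G(H,H)$. We show by noetherian induction on the support that it contains every class $[M]$.

We may assume that $M$ is a module on an irreducible reduced subscheme $X'$, with function field $\mathbb{K}$. Choose a finite extension $\mathbb{K}'$ that splits $H \otimes_Z \mathbb{K}$, and a smooth $Y$, projective over $X'$, with function field $\mathbb{K}'$. The composition factors of the bimodule $M \otimes_Z \mathbb{K}'$ have the form $L_i \otimes_{\mathbb{K}'} L_i'$, with $L_i$ a left and $L_i'$ a right module. Extend them to coherent sheaves $\cV_i$ and $\cV_i'$ on $Y$ with left and right actions of $H$. Then
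\[
[\mathbb{K}' : \mathbb{K}] \, [M] - \sum_i [\cV_i][\cV_i']
\]
vanishes at the generic point of $X'$. It is therefore a combination of bimodules with smaller support.
\end{proof}

Fix such $Y,\sa,\sa'$. Then $\varepsilon = \sa'\sa$ is an idempotent in the Grothendieck group of $Y \times_X Y$. We turn it into a direct summand of $\rho_* \C_Y$.

For constructible complexes put $\Hom^\natural(\mathcal{A},\mathcal{B}) = \bigoplus_m \Hom(\mathcal{A},\mathcal{B}[2m])$. These $\natural$-morphisms act on total cohomology groups and preserve parity. Let $\ch$ denote the Chern character with supports. By \cite[Theorems 5.11.11 and 8.6.7]{CG}, sending $\kappa$ to convolution with $\ch(\kappa) \cdot (1 \boxtimes \Td_Y)$ is an algebra homomorphism
\[
G(\cO_Y,\cO_Y) \rightarrow \End^\natural(\rho_* \C_Y).
\]
For closed $\Sigma \subset X$, the map $\ch$ intertwines the actions on sheaves supported on $\rho^{-1}(\Sigma)$ and on $H^*_{\rho^{-1}(\Sigma)}(Y) = H^*_\Sigma(\rho_*\C_Y)$.

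By the decomposition theorem, \cite{BBD}, the complex $\rho_*\C_Y$ is $\natural$-isomorphic to $\cP \oplus \cP'[1]$, with $\cP,\cP'$ semisimple perverse sheaves. Its $\natural$-endomorphism algebra is the sum of $\End(\cP) \times \End(\cP')$ and the nilpotent ideal formed by the $\Ext$ groups of positive degree. So $\varepsilon$ is conjugate to an idempotent of $\End(\cP) \times \End(\cP')$. We obtain a direct sum $\cM$ of shifts of simple perverse sheaves, and $\natural$-morphisms
\[
\alpha : \rho_*\C_Y \rightarrow \cM, \qquad \beta : \cM \rightarrow \rho_*\C_Y, \qquad \alpha\beta = 1, \quad \beta\alpha = \varepsilon.
\]
For an $H$-module $M$ supported on $\Sigma$, define
\[
\cl(M) = \alpha \ch(\sa' M) \in H^{\mathrm{even}}_\Sigma(\cM).
\]
As $\varepsilon \sa' = \sa'$, we have $\beta \cl(M) = \ch(\sa' M)$. All of this commutes with \'etale base change on $X$.

\begin{lem}\label{lem:pairing}
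Let $N$ be a right $H$-module whose support meets $\Sigma$ in a finite set. For $M$ supported on $\Sigma$,
\[
\sum_i (-1)^i \dim \Tor_i^H(N,M) = \int_Y \ch(N\sa) \cdot \beta\cl(M) \cdot \Td_Y .
\]
So the left-hand side depends only on $\cl(M)$. This remains true if $N$ is only defined after an \'etale base change.
\end{lem}

\begin{proof}
Since $\sa\sa' = [H]$, the left-hand side is the Euler characteristic of $(N\sa) \otimes^L (\sa' M)$. This class on $Y$ has compact support, and the Riemann-Roch theorem applies.
\end{proof}

\subsection{The costalks}

\begin{lem}\label{lem:point}
For every $z \in X$, the map $\cl : K_z \rightarrow H^*_{\{z\}}(\cM)$ is bijective.
\end{lem}

\begin{proof}
The primitive idempotents of $H/\mathfrak{m}_z H$ lift to an \'etale neighbourhood of $z$. They give projective right modules dual to the simple modules, so $\cl$ is injective by Lemma \ref{lem:pairing}.

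Let $F = \rho^{-1}(z)$, with its reduced structure. For surjectivity we must show that the image of $\varepsilon$ on $H^*_F(Y) = H_*(F)$ is spanned by the classes $\ch(\sa' L)$, with $L$ simple. The action of $\varepsilon$ is the slant product with the restriction of $\ch(\varepsilon)(1 \boxtimes \Td_Y)$ to $Y \times F$. This restriction lies in $H^*_F(Y) \otimes H^*(F)$. So it is enough to prove that
\begin{equation}\label{eq:kunneth}
\ch(\varepsilon)|_{Y \times F} = \sum_L \ch(\sa' L) \otimes u_L \qquad \text{for some } u_L \in H^*(F).
\end{equation}

Let $\cV$ be a sheaf occurring in $\sa$. Its derived restriction to $F$ is a bounded complex of $H \otimes_\C \cO_F$-modules. It has finite Tor-amplitude over $\cO_F$, and its cohomology is killed by $\mathfrak{m}_z$. By the Artin-Rees lemma it is quasi-isomorphic to a bounded complex of $A \otimes_\C \cO_F$-modules, where $A = H/\mathfrak{m}_z^k H$ and $k \gg 0$. Resolving by sums of modules $A \otimes \cO_F(-r)$ and truncating, we may take its terms to be locally free over $\cO_F$. It is therefore enough to prove \eqref{eq:kunneth} with $\varepsilon|_{Y \times F}$ replaced by $\sa' \otimes^L_H E$, where $E$ is a vector bundle on a connected component of $F$ with an action of $A$.

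Write $A = A_0 \oplus J$, with $A_0$ a semisimple subalgebra and $J$ the radical. Over $A_0$ we have $E = \bigoplus_L L \otimes E_L$ for some vector bundles $E_L$. Let $Q$ be the affine variety of $A$-module structures on $\bigoplus_L L \otimes \C^{\rk E_L}$ that extend the action of $A_0$. The group $\Gamma = \prod_L GL(\rk E_L)$ acts on $Q$. Every module degenerates to the associated graded of its radical filtration. So the only closed orbit is the fixed point $0$, at which $J$ acts by zero.

An affine $\Gamma$-variety has a deformation retraction onto its Kempf-Ness set, equivariant for a maximal compact subgroup of $\Gamma$; see \cite{Ne} and \cite{S}. For $Q$ the Kempf-Ness set is $\{0\}$. After choosing Hermitian metrics on the $E_L$, we obtain a continuous family $E_t$, $0 \le t \le 1$, of $A$-module structures on $E$. It starts at the given structure and ends at $\bigoplus_L L \otimes E_L$ with $J$ acting by zero.

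Now let $\cV'$ be a sheaf occurring in $\sa'$. Since $Y$ is smooth and $H$ has finite global dimension, $\cV'$ has a finite resolution $\cV'_\bullet$ by locally projective right $\cO_Y \otimes_\C H$-modules. Then $\cV'_\bullet \otimes_H E_t$ is a continuous family of complexes of vector bundles on $Y \times F$. Each is exact outside $F \times F$, because $E_t$ is supported at $z$. Hence its Chern character with supports is independent of $t$. At $t = 1$ it equals $\sum_L \ch(\cV' \otimes^L_H L) \otimes \ch(E_L)$. This proves \eqref{eq:kunneth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $X'$ be irreducible of dimension $d$, and let $i : U \hookrightarrow X$ be the inclusion of a good open subset of $X'$. Shrink $U$ so that the cohomology sheaves of $i^!\cM$ and $i^*\cM$ are local systems, and so that $U$ avoids every support of a summand of $\cM$ that does not contain $X'$. Consider the natural map of total cohomology sheaves
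\[
\iota : \cH^*(i^! \cM) \rightarrow \cH^*(i^* \cM).
\]
It is bijective on the summands with support $X'$. It vanishes on a simple perverse sheaf with larger support, because there $i^!$ lies in degrees $> -d$ and $i^*$ lies in degrees $< -d$. So the image of $\iota$ is the sum of the local systems of the summands with support $X'$. We claim that it is isomorphic to $\cE_{X'}$.

Let $z \in U$, and let $t_1,\dots,t_d$ be functions near $z$ that restrict to coordinates on $U$. Multiplication by the pull-back of the Thom class of $0 \in \C^d$ is an isomorphism $\cH^*(i^!\cM)_z \rightarrow H^*_{\{z\}}(\cM)$. That class is the Chern character of the Koszul complex of the $t_k$. So the isomorphism takes the germ of $\cl(L_U)$ to $\cl(L)$. By Lemma \ref{lem:point}, the germs $\cl(L_U)$ identify $\mathcal{K}_U$ with $\cH^*(i^!\cM)$.

The map $\beta$ identifies $\cH^*(i^*\cM)_z$ with $\varepsilon H^*(F)$, where $F = \rho^{-1}(z)$. The pairing $(\eta,u) \mapsto \int_Y \eta\, u \Td_Y$ between $H^*_F(Y)$ and $H^*(F)$ is perfect. The adjoint of $\varepsilon$ is the action of its transpose, which is the idempotent that our construction attaches to $H^{\mathrm{op}}$. By Lemma \ref{lem:point} for $H^{\mathrm{op}}$, the image of the transpose is spanned by the classes $\ch(L'\sa)$, with $L'$ a simple right module at $z$. Thus these classes separate the elements of $\varepsilon H^*(F)$. By Lemma \ref{lem:pairing}, pairing $\ch(L'\sa)$ with $\beta\iota\cl(L_U)$ gives $(L',L)_U$. So the kernel of $\iota$ is the subspace in Definition \ref{defn:E}, and the claim follows.

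In particular only finitely many $\cE_{X'}$ are non-zero. By Lemma \ref{lem:point} the costalks of $\cM$ lie in even degrees. Looking at a general point of $X'$, we see that each summand with support $X'$ is a perverse sheaf shifted by an integer congruent to $d$ modulo $2$. So $\cM$ is $\natural$-isomorphic to the complex in the theorem, and the statement about costalks follows from Lemma \ref{lem:point}. The statement about stalks follows by Verdier duality, as each $\cE_{X'}$ is self-dual.
\end{proof}

\section{The McKay sheaf}\label{sec:mckay}

We return to the notation of Section \ref{sec:cherednik}. Since $H/\mathfrak{m}_z H$ is constant along leaves, each leaf $S$ is a good open subset of $\overline{S}$. So $\cE_S := \cE_{\overline{S}}$ is a local system on the whole of $S$.

\begin{lem}\label{lem:leaves}
If $X'$ is not the closure of a leaf then $\cE_{X'} = 0$. On the open leaf, $\cE_S$ is constant of rank one. Each $\IC(\overline{S},\cE_S)$ is $\C^\times$-equivariant, and its cohomology sheaves have constant rank along every leaf.
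\end{lem}

\begin{proof}
Let $S$ be the leaf containing the generic point of $X'$, and choose a good $U \subset X' \cap S$. Suppose that $U$ has codimension $r > 0$ in $S$. Locally, $L_U$ is the restriction of $L_S$, so it has a Koszul resolution by copies of $L_S$. Hence
\[
(L',L)_U = \sum_k (-1)^k \binom{r}{k} (L',L)_S = 0.
\]
On the open leaf $H$ is Azumaya, so there is one simple module at each point and \eqref{eq:form} equals $1$. Equivariance holds because $\C^\times$ acts on $H$ by automorphisms.

Finally, the local flows of Hamiltonian vector fields preserve every leaf. By parallel transport they preserve $\cE_S$, and therefore $\IC(\overline{S},\cE_S)$. They act locally transitively on each leaf, which gives the last claim.
\end{proof}

Leaves have even dimension. So we may take the complex $\cM$ of Section \ref{sec:general} to be the McKay sheaf \eqref{eq:M}, and Theorem \ref{thm:general} gives part (1) of the theorem in the introduction. This argument applies without change to every symplectic reflection algebra at $t=0$.

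\begin{lem}\label{lem:fibre}
\begin{enumerate}
\item Let $\cP = \IC(\overline{S},\cE_S)$ and let $z$ be a fixed point. Then $H^*_{\Lambda_z}(\cP)$ lies in degree zero, where it is the Borel-Moore homology group $H^{BM}_{\dim S}(\Lambda_z \cap S,\cE_S)$. Its dimension is the total dimension of the stalk $\cP_z$.
\item For every $b \in \h$, the space $H^*_{\pi^{-1}(b)}(\cM)$ lies in degree zero, and $\chi \mapsto \cl(\Delta(b,\chi))$ is an isomorphism from $R(W_b)$ onto it.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Lemma \ref{lem:leaves}, the stalks of $\cP$ along a leaf $S' \neq S$ lie in degrees $< -\dim S'$. They lie in even degrees, so in degrees $\le -\dim S' - 2$. By Lemma \ref{lem:half}, such a leaf contributes to $H^m_c(\Lambda_z,\cP)$ and $H^m_c(\Lambda'_z,\cP)$ only for $m \le -2$. The leaf $S$ contributes only for $m \le 0$. Thus both groups vanish for $m > 0$, and
\[
H^0_c(\Lambda_z,\cP) = H^{\dim S}_c(\Lambda_z \cap S,\cE_S).
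\]
By Verdier duality, $H^m_{\Lambda_z}(\cP)$ vanishes for $m<0$ and is as stated for $m = 0$.

Braden's theorem, \cite[Theorem 1]{Br}, applies to an equivariant complex on a normal variety with a $\C^\times$-action. It gives $H^m_{\Lambda_z}(\cP) \simeq H^m_c(\Lambda'_z,\cP)$. So only $m=0$ occurs, and the dimension is the Euler characteristic of $H^*_c(\Lambda'_z,\cP)$. As $\C^\times$ has no fixed point on $\Lambda'_z \setminus \{z\}$, this is the Euler characteristic of $\cP_z$. That stalk lies in even degrees.

(2) First let $b = 0$. By (1) and Theorem \ref{thm:general}, the space $H^*_\Lambda(\cM)$ lies in degree zero, and its dimension is the number of simple modules over the fixed points, namely $|\Irr W|$. For general $b$ put $P = W_b$. The McKay sheaf is compatible with \'etale base change and Morita equivalence. So Proposition \ref{prop:fact} shows that $H^*_{\pi^{-1}(b)}(\cM)$ lies in degree zero and has dimension $|\Irr P|$.

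It remains to prove injectivity. For $\psi \in \Irr P$ consider the right module
\[
N_\psi = \psi^* \otimes_{\C[\h^*] \rtimes P} H(P),
\]
where $\h \subset \C[\h^*]$ acts on $\psi^*$ by zero. Its support in $X(P)$ meets the fibre over $b$ in a finite set. By the PBW theorem, $\Tor_i^{H(P)}(N_\psi,\Delta_P(b,\chi))$ is $\Hom_P(\psi,\chi)$ for $i=0$, and vanishes otherwise. Transport $N_\psi$ to $H_\Omega$ by Proposition \ref{prop:fact}. Then Lemma \ref{lem:pairing} shows that $\cl(\Delta(b,\chi))$ determines $\chi$.
\end{proof}

For $g \in W$, let $q_g : \h^g \rightarrow \h/W$ be the natural finite map, and let $\omega$ be the dualizing complex of $\h^g$. Let $\cD_g$ be the summand of $q_{g*}\omega$ that is invariant under the centralizer $C_W(g)$.

\begin{thm}\label{thm:push}
There is an isomorphism $\pi_* \cM \simeq \bigoplus_{g} \cD_g$, where $g$ runs over representatives of the conjugacy classes of $W$. Consequently part (2) of the theorem in the introduction holds.
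\end{thm}

\begin{proof}
For a character $\lambda$ of the cyclic group $\langle g \rangle$, consider the $H \otimes \C[\h^g]$-module
\[
M_\lambda = H \otimes_{\C[\h] \rtimes \langle g \rangle} (\C[\h^g] \otimes \lambda).
\]
It is free over $\C[\h^g]$, and its fibre at $b \in \h^g$ is $\Delta(b,\Ind_{\langle g \rangle}^{W_b} \lambda)$. It is supported on the closed subset $X_g = X \times_{\h/W} \h^g$ of $X \times \h^g$. Applying the construction of $\cl$ on $Y \times \h^g$ gives a class
\[
\sum_\lambda \lambda(g^{-1}) \cl(M_\lambda) \in H^{\mathrm{even}}_{X_g}(X \times \h^g, \cM \boxtimes \C).
\]
By base change, and because $\h^g$ is smooth, this group is
\[
H^{\mathrm{even}}(\h^g, q_g^! \pi_* \cM) = \Hom^\natural(q_{g*}\omega, \pi_*\cM).
\]
So we have a $\natural$-morphism $\theta_g : q_{g*}\omega \rightarrow \pi_*\cM$.

The costalk of $q_{g*}\omega$ at a point of $\h/W$ lies in degree zero and has a basis indexed by the points $b \in \h^g$ above it. The costalk of $\pi_*\cM$ there is $H^*_{\pi^{-1}(b)}(\cM)$. The Chern character commutes with restriction to $Y \times \{b\}$. Therefore $\theta_g$ sends the basis vector of $b$ to $\cl(\Delta(b,\delta_{g,b}))$, where
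\[
\delta_{g,b} = \Ind_{\langle g \rangle}^{W_b} \sum_\lambda \lambda(g^{-1}) \lambda.
\]
This is a non-zero multiple of the characteristic function of the class of $g$ in $W_b$. The class of $\Delta(b,\delta_{g,b})$ depends only on the $W$-orbit of the pair $(g,b)$.

Restrict each $\theta_g$ to $\cD_g$ and take the sum $\theta$. The costalk of $\bigoplus_g \cD_g$ at the orbit $W b$ has a basis indexed by the $W$-orbits of pairs $(g,b')$ with $b' \in Wb \cap \h^g$. These orbits correspond to the conjugacy classes of $W_b$. By Lemma \ref{lem:fibre}(2), $\theta$ is bijective on every costalk. On both sides the costalks lie in degree zero, so only the degree zero component of $\theta$ acts on them. That component is a morphism of complexes which is bijective on all costalks. Hence it is an isomorphism.

If $\codim \h^g = j$, then $H^*(\h/W,\cD_g)$ is one-dimensional and lies in degree $2j - 2n$. So $H^{2j-2n}(X,\cM) \simeq R_j(W)$, and the odd cohomology of $\cM$ vanishes. Finally,
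\[
H^{m-2n}(X,\IC(\overline{S},\cE_S)) = \IH^{m - \codim S}(\overline{S},\cE_S). \qedhere
\]
\end{proof}

We can now prove part (3).

\begin{thm}\label{thm:IH}
The cellular characters of the components of $\Lambda$ are linearly independent, and $\IH^{2j}(X) \simeq \Cell_{\cc}(W) \cap R_j(W)$ for all $j$.
\end{thm}

\begin{proof}
Put $\cD^j = \bigoplus_{\codim \h^g = j} \cD_g$. Let $p$ be the idempotent endomorphism of $\pi_*\cM \simeq \bigoplus_j \cD^j$ that projects onto $\pi_*\IC(X)$. By Lemma \ref{lem:fibre}(2) the costalk at $0$ is $R(W)$. By the proof of Theorem \ref{thm:push}, the costalk of $\cD^j$ is the subspace $R_j(W)$.

We first show that the kernel of $p$ on $R(W)$ is $\cN(W)$. By Lemma \ref{lem:fibre}(1), the image of $p$ is $H^{BM}_{2n}(\Lambda \cap X_{\mathrm{reg}})$, and $p$ is restriction to $X_{\mathrm{reg}}$. An element of this group vanishes if and only if it vanishes near a general point $z$ of each component $C$ of $\Lambda$. Near $z$, the class $\cl(\Delta(0,\chi))$ equals $m_C(\chi)\cl(L_U)$, where $L$ is the simple module at $z$ and $U \subset C$ is good. The germ of $\cl(L_U)$ is non-zero, as we saw in the proof of Theorem \ref{thm:general}. So $\ker p = \cN(W)$. The rank of $p$ is the number of components, which proves the linear independence.

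The Verdier dual of $\cD^j$ is a sheaf whose support has dimension $n-j$, and which has no non-zero local sections with support of smaller dimension. Hence $\Hom(\cD^j,\cD^{j'}) = 0$ for $j' > j$. So $p$ is block triangular, with idempotent diagonal blocks $p_j \in \End(\cD^j)$. The cohomology of $\cD^j$ lies in degree $2j-2n$ only. Therefore $\dim \IH^{2j}(X)$ is the rank of $p_j$ on $H^*(\h/W,\cD^j)$.

The dual of the image of $p_j$ is a summand of the dual of $\cD^j$. It is thus a sheaf that is locally constant along the orbits of the scaling action on $\h/W$. Its Euler characteristic with compact supports equals the dimension of its stalk at $0$. It follows that $\dim \IH^{2j}(X)$ is also the rank of $p_j$ on $R_j(W)$. By Lemma \ref{lem:graded} the kernel $\cN(W)$ of $p$ is graded, so this rank is
\[
\dim R_j(W) - \dim (\cN(W) \cap R_j(W)) = \dim (\Cell_{\cc}(W) \cap R_j(W)). \qedhere
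\]
\end{proof}

\begin{cor}\label{cor:family}
Let $z$ be a fixed point and $\mathcal{F}$ its Calogero-Moser family. Then
\[
|\mathcal{F}| = \sum_S \dim H^{BM}_{\dim S}(\Lambda_z \cap S,\cE_S),
\]
and the total dimension of the stalk $\IC(X)_z$ is the number of cellular characters with constituents in $\mathcal{F}$. If $X$ is rationally smooth, then $H^{2j}(X)$ is isomorphic to the intersection of $R_j(W)$ with the span of the characters $\sum_{\chi \in \mathcal{F}} \chi(1)\chi$, as $\mathcal{F}$ runs over the families.
\end{cor}

\begin{proof}
The first two statements follow from Theorem \ref{thm:general} and Lemma \ref{lem:fibre}(1), since $\Delta(0,\chi)$ is supported on $\Lambda_z$ exactly when $\chi \in \mathcal{F}$. If $X$ is rationally smooth, they show that each $\Lambda_z$ is irreducible. As $\ee\Delta(0,\chi)$ has rank $\chi(1)$ over $\h^*/W$, the cellular character of $\Lambda_z$ is then proportional to $\sum_{\chi \in \mathcal{F}} \chi(1)\chi$. Now apply Theorem \ref{thm:IH}.
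\end{proof}

\begin{cor}\label{cor:terminal}
Assume that $\h^W = 0$, and let $Y_0 \rightarrow (\h \oplus \h^*)/W$ be a $\mathbb{Q}$-factorial terminalization. Then $Y_0$ has no odd intersection cohomology, and $\IH^{2j}(Y_0) \simeq \Cell_{\cc}(W) \cap R_j(W)$ for generic $\cc$.
\end{cor}

\begin{proof}
We use the following consequence of the work of Namikawa, \cite{N1}, \cite{N2}, \cite{N3}, and Bellamy, \cite{B3}. A general line in the base of the universal Poisson deformation of $Y_0$ gives a $\C^\times$-equivariant family $f : \mathcal{Y} \rightarrow \C$ with $f^{-1}(0) = Y_0$ and $f^{-1}(1) \simeq X_{\cc}(W)$, for generic $\cc$. The family is locally trivial on $\mathcal{Y}$. It factors through a projective morphism $\mu$ to an affine variety, which $\C^\times$ contracts to a point.

By local triviality, $\IC(\mathcal{Y})$ restricts to a shift of the intersection complex of each fibre, and its vanishing cycles for $f$ are zero. As $\mu$ is proper, the vanishing cycles of $\mu_*\IC(\mathcal{Y})$ are zero too. So the stalk of this complex at the vertex is the cohomology of the Milnor fibre there. The contracting action identifies the former with $\IH^*(Y_0)$ and the latter with $\IH^*(f^{-1}(1))$. Now apply Theorems \ref{thm:push} and \ref{thm:IH}.
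\end{proof}

\begin{example}
Let $W$ be the dihedral group of order $2m$, with $m \ge 4$, and let $\cc \neq 0$ be constant. The space $X$ has one singular point $z$, which is the singularity studied in \cite{BBFJLS}. Its family $\mathcal{F}$ consists of all the irreducible characters other than the trivial and sign characters. Let $\phi$ be the sum of the irreducible characters of degree two. By \cite{Bo}, the cellular characters of $\mathcal{F}$ are $\phi$ alone if $m$ is odd. If $m$ is even they are $\phi + \epsilon_1$ and $\phi + \epsilon_2$, where $\epsilon_1,\epsilon_2$ are the linear characters in $\mathcal{F}$. The two remaining cellular characters are the trivial and sign characters. Our results give
\[
\begin{array}{c|c|c|c|c}
 & \sum_j \dim \IH^{2j}(X) \, t^j & \dim \IC(X)_z & \dim \cE_{\{z\}} & |\mathcal{F}| \\ \hline
m \text{ odd} & 1 + t + t^2 & 1 & (m-3)/2 & (m-1)/2 \\
m \text{ even} & 1 + 2t + t^2 & 2 & m/2 - 1 & m/2 + 1
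\end{array}
\]
For $m = 4$ the singularity is that of the minimal nilpotent orbit closure of $\mathfrak{sl}_3$. Near $z$, the McKay sheaf is then the direct image from the resolution $T^*\mathbb{P}^2$, and the three characters in $\mathcal{F}$ match the three cohomology classes of $\mathbb{P}^2$. For odd $m$ the variety $X$ is rationally smooth, and the skyscraper summand of $\cM$ accounts for all but one of the simple modules at $z$.
\end{example}

\end{document}
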